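# Finite projective planes of odd order without ovals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are infinitely many finite projective planes with no oval, and give the first examples of odd order. For every odd prime power $q>2000$ and every $h\ge2$, we exhibit an André plane of order $n=q^h$ in which every arc has fewer than $n-\sqrt n/10$ points. The main step extends Segre's theorem to non-Desarguesian planes: if an affine plane of large odd order $n$ shares all but $n/1000$ parallel classes with $\mathrm{AG}(2,n)$, then the affine part of each of its ovals lies on a conic. We also classify the ovals of the Hall planes of odd order $q^2$ for $q>1000$.

## 1. Introduction

An *arc* in a projective plane of order $n$ is a set of points with no three collinear. An *oval* is an arc with $n+1$ points. Segre [16] proved that every oval of $\mathrm{PG}(2,n)$, $n$ odd, is a conic. He later showed that every arc of that plane with more than $n-\sqrt n/4+7/4$ points lies on a conic [17].

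### Previous results

The existence of ovals in non-Desarguesian planes is an old question; see [8]. Penttila, Royle and Simpson [14] found by computer that four planes of order 16 have no oval. To our knowledge these were the only known examples. Whether a plane of odd order can lack ovals is recorded as open as recently as [4, footnote 4]. Allen and Sheekey [1] found a translation plane of order 64 with no *translation* hyperoval.

The usual source of ovals is inheritance: one changes some lines of $\mathrm{PG}(2,n)$ and asks whether a given oval remains an arc. Barwick and Jackson [7, §5] ask this for translation ovals. For odd order, Korchmáros [12] found inherited ovals in Hall planes. Blokhuis, Kovács, Nagy and Szőnyi [8] completed the determination of the conics that remain arcs in Hall planes. Barwick, Hui and Jackson [6] did the same for André planes of order $q^h$, with $h\ge3$ prime and $q\ge h$.

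These results say nothing about ovals that are not inherited. As noted in [8], no embedding theorem like Segre's was known for non-Desarguesian planes. We prove such a theorem and use it to answer the existence question.

### New results

Throughout, $n$ is an odd prime power, $\mathbb F=\mathbb F_n$, and *conic* means nondegenerate conic.

Let $n=q^h$ with $h\ge2$, let $\mathrm{Nm}:\mathbb F\to\mathbb F_q$ be the norm, and let $\Lambda\subseteq\mathbb F_q^*$. The André plane $\Pi_\Lambda$ [2] is the projective completion of the affine translation plane on $\mathbb F^2$ with lines
$$x=c,\qquad y=mx+b\quad(\mathrm{Nm}(m)\notin\Lambda),\qquad y=mx^q+b\quad(\mathrm{Nm}(m)\in\Lambda).$$

**Theorem 1.** *Let $q>2000$ be an odd prime power, $h\ge2$ and $n=q^h$. Let $\lambda_0\ne-1$ be a nonsquare of $\mathbb F_q$. Suppose that $\{1,\lambda_0\}\subseteq\Lambda$ and $|\Lambda|\le(q-1)/1000$; for example, $\Lambda=\{1,\lambda_0\}$. Then every arc of $\Pi_\Lambda$ has fewer than $n-\sqrt n/10$ points. In particular, $\Pi_\Lambda$ has no oval.*

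Thus every odd square prime power greater than $4\cdot10^6$ is the order of a plane without ovals.

The next theorem requires no symmetry of the plane or of the arc.

**Theorem 2.** *Let $n\ge10^6$ be an odd prime power. Let $\Pi$ be an affine plane on the point set $\mathbb F^2$ containing all but at most $n/1000$ of the parallel classes of $\mathrm{AG}(2,n)$. If $K$ is an arc of the projective completion of $\Pi$ and $|K|\ge n-\sqrt n/10$, then the affine points of $K$ lie on a conic of $\mathrm{PG}(2,n)$.*

The Hall plane of order $q^2$ is obtained from $\mathrm{AG}(2,q^2)$ by deleting the lines parallel to nonzero vectors of $\mathbb F_q^2$, adding the cosets of the sets $\gamma\mathbb F_q^2$ for $\gamma\in\mathbb F_{q^2}^*$, and completing projectively.

**Theorem 3.** *Let $q>1000$ be an odd prime power. The ovals of the Hall plane of order $q^2$ are exactly the conics*
$$B(P-P_0)=\kappa,$$
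*including their two points at infinity, where $B$ is an anisotropic binary quadratic form over $\mathbb F_q$, $P_0\in\mathbb F_{q^2}^2$, and $\kappa$ is a nonsquare of $\mathbb F_{q^2}$. They form a single orbit under the collineation group.*

These sets were known to be ovals [8, 12]. What is new is that there are no others.

All three theorems rest on the following statement about the Desarguesian plane. A *tangent* to a point set is a line meeting it in exactly one point.

**Theorem 4.** *Let $n\ge10^6$ be an odd prime power, and let $D$ be a set of at most $n/1000$ directions of $\mathrm{AG}(2,n)$. Let $A$ be a nonempty set of at most $n+2$ points of $\mathrm{AG}(2,n)$ such that*

1. *every line with direction outside $D$ contains at most two points of $A$;*
2. *every point of $A$ is on at most $\sqrt n/9$ tangents to $A$ with direction outside $D$.*

*Then $A$ lies on a conic.*

### Method

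Segre's lemma of tangents shows that the tangents of an arc lie on a curve of small degree in the dual plane. For a set with collinear triples, his tangent polynomials become rational functions, with poles at the long secants. Versions of the lemma that allow long secants appear in Blokhuis–Seress–Wilbrink [9] and Ball–Csajbók [5].

We glue the squares of these functions into one rational function $V/U$. The denominator is found by linear algebra, as in Berlekamp–Welch decoding and its bivariate version [15]. Our bound on the degrees of $U$ and $V$ is linear in $n$, far too large for the Hasse–Weil bound. The key point is that the components of *odd* multiplicity have total degree less than $\sqrt n/3$. One of these components is the dual of the required conic.

## 2. Algebraic tools

Forms and curves are taken over an algebraic closure $\mathbb K$ of $\mathbb F$. A point is *rational* if it is defined over $\mathbb F$. We write $I_z(F,G)$ for the intersection number of two plane curves at $z$, and $m_z(F)$ for the multiplicity of $F$ at $z$. Besides Bézout's theorem, we use the following standard facts.

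**(F1)** A squarefree ternary form $W$ of degree $w$ satisfies $\sum_z m_z(W)(m_z(W)-1)\le w(w-1)$. See [11, §5.4].

**(F2)** An absolutely irreducible plane curve of degree $c$ defined over $\mathbb F$ has at most $n+1+(c-1)(c-2)\sqrt n$ rational points [3]. An irreducible curve of degree $c$ not defined over $\mathbb F$ has at most $c^2$ rational points, since they also lie on its Frobenius conjugate.

**(F3)** Let $\chi$ be the quadratic character of $\mathbb F_s$, $s$ odd, with $\chi(0)=0$. If $g\in\mathbb F_s[X]$ is not a constant times a square, then $|\sum_{x\in\mathbb F_s}\chi(g(x))|\le(\deg g-1)\sqrt s$. See [13, Theorem 5.41].

**Lemma 5.** *Let $F,G$ be coprime forms. Let $L_1,\dots,L_k$ be distinct lines through $z$, none dividing $FG$. Suppose that $a\ge0$ and $I_z(F,L_i)\le I_z(G,L_i)+a$ for all $i$. Then*

(a) $I_z(F,L_i)\le I_z(F,G)+a$ *for each $i$;*

(b) $\sum_i I_z(F,L_i)\le I_z(F,G)+(k+a)\,m_z(F)$.

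*Proof.* Work in the completed local ring $R=\mathbb K[[x,y]]$ at $z$, and let $\Phi$ be a divisor of $F$ in $R$. Since $R/(L_i)$ is a power series ring in one variable,
$$\min\{I_z(\Phi,L_i),I_z(G,L_i)\}=\dim R/(\Phi,G,L_i)\le I_z(\Phi,G).$$
The left side is at least $I_z(\Phi,L_i)-a$. Hence $I_z(\Phi,L_i)\le I_z(\Phi,G)+a$. Taking $\Phi=F$ gives (a).

If $\Phi$ is irreducible in $R$, it has a single tangent line. Then $I_z(\Phi,L_i)=m_z(\Phi)$ for all but at most one $i$, so
$$\sum_i I_z(\Phi,L_i)\le I_z(\Phi,G)+a+k\,m_z(\Phi)\le I_z(\Phi,G)+(k+a)m_z(\Phi).$$
Summing over the irreducible factors of $F$ in $R$, with multiplicity, gives (b). ∎

**Lemma 6.** *Let $L_1,\dots,L_N$ be distinct lines of the projective plane, and let $g_i$ be a form of degree $e$ on $L_i$, possibly zero. Assume the following.*

- *If $z$ is on exactly two of the lines, $L_i$ and $L_j$, then $g_i$ and $g_j$ agree on a coordinate vector of $z$.*
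- *If $z$ is on exactly $k\ge3$ of the lines, then each corresponding $g_i$ vanishes at $z$ to order at least $k-1$.*

*Then some ternary form of degree $e$ restricts to $g_i$ on $L_i$ for every $i$.*

*Proof.* Fix a point $z$ on $k\ge1$ of the lines, and dehomogenise in an affine chart with origin $z$. We first find a polynomial $\varphi_z$, of any degree, that agrees with $g_i$ on every $L_i$ through $z$.

For $k=1$ this is clear. For $k=2$, take the lines as coordinate axes and put $\varphi_z=g_i(x)+g_j(y)-g_i(0)$. For $k\ge3$, let $M_i$ be the product of the $k-1$ lines through $z$ other than $L_i$. By hypothesis, $g_i=\gamma_iM_i$ on $L_i$ for some polynomial $\gamma_i$. Put $\varphi_z=\sum_i\gamma_iM_i$.

Now suppose that a form $V$ of degree $e$ has the required restrictions to $L_1,\dots,L_{r-1}$. For $z\in L_r$, the polynomial $\varphi_z-V$ is divisible by every $L_i$ through $z$ with $i<r$. So $g_r-V|_{L_r}$ vanishes at $z$ to order at least the number of those lines. Therefore
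$$g_r-V=L_1\cdots L_{r-1}G\quad\text{on }L_r$$
for some form $G$ of degree $e-r+1$, where $G=0$ if $e<r-1$. Replace $V$ by $V+L_1\cdots L_{r-1}G$ and continue by induction. ∎

## 3. Proof of Theorems 4 and 2

Let $A$ and $D$ be as in Theorem 4. Put
$$N=|A|,\qquad t=n+2-N,\qquad \tau=\sqrt n/9,\qquad \rho=n/900.$$
Since $n\ge10^6$, we have $|D|+\tau\le\rho$.

We work in the dual plane. To $P=(a,b)\in A$ associate the linear form $L_P=aX+bY+Z$, and use the same symbol for the line it defines. For any point $z$ over $\mathbb K$, let $k_z$ be the number of lines $L_P$ through $z$.

A rational point $z$ represents a line of the original plane containing $k_z$ points of $A$. A point that is not rational has $k_z\le1$. Call $z$ a *node* if $k_z=2$.

By the hypotheses, each $L_P$ contains at least $n+1-\rho$ nodes. Since $\sum_{z\in L_P}(k_z-1)=N-1\le n+1$, it follows that
$$0\le t\le\rho,\qquad \sum_{z\in L_P,\ k_z\ge3}(k_z-1)\le\rho,\qquad \sum_{k_z\ge3}k_z(k_z-1)\le N\rho. \tag{1}$$
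The third inequality is the sum of the second over $P\in A$. In particular,
$$N>899\rho>0.998\,n,\qquad \sqrt{N\rho}<0.0334\,N, \tag{2}$$
and each $L_P$ contains more than $0.99N$ nodes.

### Step 1. The lemma of tangents

Let $H=X^nY-XY^n$. On $L_P$ we may use $(X:Y)$ as coordinates. Thus $H|_{L_P}$ has a simple zero at each rational point and no other zero. Define
$$f_P=\left.\frac{H}{\prod_{P'\in A\setminus\{P\}}L_{P'}}\right|_{L_P}.$$
This is a nonzero homogeneous rational function of degree $t$ on $L_P$, and
$$\operatorname{ord}_z f_P=\begin{cases}2-k_z&\text{if $z$ is rational},\\0&\text{otherwise.}\end{cases} \tag{3}$$

If $z=L_P\cap L_{P'}$ is a node, then on any coordinate vector of $z$,
$$f_P(z)=-f_{P'}(z)\ne0. \tag{4}$$
Indeed, $M=L_{P'}-L_P$ is a nonzero linear form in $X,Y$ over $\mathbb F$, so it divides $H$. We have $L_{P'}=M$ on $L_P$, and $L_P=-M$ on $L_{P'}$. Hence $f_P$ and $-f_{P'}$ are both restrictions of
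$$\frac{H/M}{\prod_{P''\ne P,P'}L_{P''}},$$
which is regular at $z$. The value is nonzero by (3).

### Step 2. A global rational function

**Claim.** *There are coprime forms $U,V$, neither divisible by any $L_P$, such that*
$$\deg U\le\deg V<0.085N,\qquad V=Uf_P^2\ \text{ on }L_P\ \text{ for all }P\in A. \tag{5}$$

We seek a nonzero form $U_1$ whose restriction to each $L_P$ vanishes to order at least $3k_z-5$ at each $z\in L_P$ with $k_z\ge3$. By (1), this imposes at most $3N\rho$ linear conditions. The space of forms of degree $d=\lfloor\sqrt{6N\rho}\rfloor$ has dimension $(d+1)(d+2)/2>3N\rho$. So $U_1$ exists with degree $d$. By (1) and (2),
$$d<0.082N,\qquad d+2t<0.085N.$$

By (3), the function $g_P=U_1f_P^2$ has no poles on $L_P$, so it is a form of degree $d+2t$. At a point with $k_z\ge3$ it vanishes to order at least
$$(3k_z-5)+2(2-k_z)=k_z-1.$$
By (4), the forms $g_P$ agree at the nodes. Lemma 6 gives a form $V_1$ of degree $d+2t$ with $V_1=U_1f_P^2$ on every $L_P$.

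Call $P$ *exceptional* if $L_P$ divides $U_1$. There are at most $d<N$ exceptional points, so $V_1\ne0$. Divide $U_1$ and $V_1$ by their greatest common divisor to obtain $U$ and $V$. Then $\deg V=\deg U+2t$, and $V=Uf_P^2$ on $L_P$ whenever $P$ is not exceptional.

Let $P$ be exceptional. By (1) and (3), the function $V-Uf_P^2$ on $L_P$ has at most $2\rho$ poles, counted with multiplicity. If it is nonzero, it therefore has at most $\deg V+2\rho<0.09N$ zeros. But by (4) it vanishes at every node $L_P\cap L_{P'}$ with $P'$ not exceptional, and there are more than $0.99N-d>0.9N$ of these. So it is identically zero.

Finally, if some $L_P$ divided one of $U,V$, the identity $V=Uf_P^2$ would force it to divide both. This proves the claim.

### Step 3. The odd part

Let $W_U$ and $W_V$ be the products of the distinct irreducible factors occurring to odd multiplicity in $U$ and $V$, respectively. Put $W=W_UW_V$ and $w=\deg W$. Then $W$ is squarefree, and $UV=WS^2$ for some form $S$.

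On $L_P$ we have $WS^2=(Uf_P)^2\ne0$. Consequently,
$$I_z(W,L_P)\ \text{ is even for all }P\in A\text{ and }z\in L_P. \tag{6}$$
A smooth point of $W$ has only one tangent line, so (6) implies
$$k_z\ge2\ \Longrightarrow\ m_z(W)\ne1. \tag{7}$$

**Claim.** $w>0$.

Otherwise $W=1$, and $S=\varepsilon_PUf_P$ on $L_P$ for some sign $\varepsilon_P=\pm1$. Form a graph on $A$ by joining $P$ and $P'$ when $L_P\cap L_{P'}$ is a node at which $U$ does not vanish. By (4), adjacent points have opposite signs. Since $n$ is odd, the graph is bipartite. But every vertex has degree greater than $0.99N-\deg U>N/2$, a contradiction.

### Step 4. The odd part contains many tangents

Let $T$ be the set of rational points $z$ of $W$ with $k_z=1$. These represent tangents to $A$.

**Claim.**
$$|T|\ge0.344\,Nw. \tag{8}$$

Put
$$c_z=\sum_{P\in A}I_z(W,L_P),\qquad J_z=I_z(W_U,V)+I_z(W_V,U).$$
Since $U$ and $V$ are coprime, Bézout's theorem and (5) give
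$$\sum_zc_z=Nw,\qquad \sum_zJ_z\le0.085\,Nw. \tag{9}$$
For $z\in L_P$, we have $I_z(V,L_P)-I_z(U,L_P)=2\operatorname{ord}_zf_P$ by (5). Hence
$$I_z(W_U,L_P)\le I_z(V,L_P)-2\operatorname{ord}_zf_P,$$
$$I_z(W_V,L_P)\le I_z(U,L_P)+2\operatorname{ord}_zf_P.$$
At each point with $k_z\ge1$, we apply Lemma 5 to the pairs $(W_U,V)$ and $(W_V,U)$, using (3).

- If $z$ is a node or is not rational, take $a=0$ for both pairs. Part (a) gives $c_z\le2J_z$.
- If $z$ is rational and $k_z=1$, take $a=0$ and $a=2$, respectively. Part (a) gives $c_z\le J_z+2$. Moreover, $c_z=0$ unless $z\in T$.
- If $k_z\ge3$, take $a=2k_z-4$ and $a=0$, respectively. Part (b) gives $c_z\le J_z+(3k_z-4)m_z(W)$.

Summing and using (9), we obtain
$$Nw\le0.17\,Nw+2|T|+\sum_{k_z\ge3}(3k_z-4)m_z(W). \tag{10}$$
By (1),
$$\sum_{k_z\ge3}(3k_z-4)^2\le9\sum_{k_z\ge3}k_z(k_z-1)\le9N\rho.$$
By (7) and (F1),
$$\sum_{k_z\ge3}m_z(W)^2\le2\sum_zm_z(W)(m_z(W)-1)\le2w^2.$$
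By Cauchy–Schwarz and (2), the last sum in (10) is at most $3\sqrt2\,w\sqrt{N\rho}<0.142\,Nw$. Thus $2|T|\ge0.688\,Nw$, proving (8).

### Step 5. The odd part has small degree

At most $\tau N$ points of $T$ represent tangents with direction outside $D$.

The lines with a given direction are represented by points of a line $M$ through $(0:0:1)$. This line is different from every $L_P$. We claim that $|T\cap M|\le w$. If $M$ does not divide $W$, this is Bézout's theorem. If $M$ divides $W$, then (6) shows that each point of $T\cap M$ also lies on $W/M$. Since $W$ is squarefree, there are at most $w-1$ such points.

Therefore
$$|T|\le\tau N+|D|w\le\tau N+0.002\,Nw.$$
Comparison with (8) gives $0.342\,w\le\tau$. Hence
$$w<3\tau=\sqrt n/3. \tag{11}$$

### Step 6. The conic

By (F1) and (11), $W$ has at most $w^2/2\le nw/6000$ singular points. By (2) and (8), more than $0.34\,nw$ points of $T$ are therefore smooth points of $W$. Since $w>0$, some irreducible component $\Gamma$ of $W$, of degree $c$, contains more than $0.34\,nc$ of these points. At each of them, (6) shows that some $L_P$ is the tangent line of $\Gamma$.

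We have $c\ne1$, since no $L_P$ divides $W$. Also $c^2<0.34\,nc$, so (F2) shows that $\Gamma$ is defined over $\mathbb F$ and that
$$0.34\,nc<n+1+(c-1)(c-2)\sqrt n. \tag{12}$$
Inequality (12) fails at $c=3$. It also fails at the real value $c=\sqrt n/3$: there the right side is at most $n+1+nc/3$, while
$$(0.34-1/3)\,nc=nc/150>2n.$$
The right side minus the left side is convex in $c$, so (12) fails throughout $[3,\sqrt n/3]$. By (11), $c=2$.

Thus $\Gamma$ is a conic, and more than $0.68n$ of the lines $L_P$ are tangent to it. In odd characteristic, the tangents of a conic form a conic in the dual plane. So there is a conic $C$ of the original plane with $|A\cap C|>0.68n$.

Suppose that $P\in A\setminus C$. At least $(n-1)/2$ lines through $P$ contain two points of $C$. At most $0.32n+1$ of them contain a point of $C\setminus A$. Hence more than $0.17n>|D|$ lines through $P$ contain at least three points of $A$. This contradicts the first hypothesis. So $A\subseteq C$, and Theorem 4 is proved. ∎

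### Proof of Theorem 2

Let $A$ be the affine part of $K$. Let $D$ be the set of directions of the parallel classes of $\mathrm{AG}(2,n)$ that are not in $\Pi$. Then
$$n-\sqrt n/10-2\le|A|\le n+2.$$
In $\Pi$, each point of $A$ lies on exactly $n+2-|A|$ tangents to $A$, and this is at most $\sqrt n/10+4\le\sqrt n/9$. Every line with direction outside $D$ is a line of $\Pi$. So Theorem 4 applies. ∎

## 4. Planes without ovals

It remains to show that no conic comes close to being an arc of $\Pi_\Lambda$. As in [6, 8], we use inscribed triangles. Here we need a quantitative count, valid for all $h\ge2$.

In this section $q>1000$ and $n=q^h$. Let $\chi$ and $\eta$ be the quadratic characters of $\mathbb F$ and $\mathbb F_q$, so that $\chi=\eta\circ\mathrm{Nm}$.

Let $C$ be a conic. Write the quadratic part of its affine equation, and the discriminant of that part, as
$$Q(x,y)=ax^2+bxy+cy^2,\qquad \Delta=b^2-4ac.$$
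Translations are collineations of $\Pi_\Lambda$. So when $\Delta\ne0$ we may, and do, translate $C$ and rescale its equation to $Q(x,y)=1$.

The next lemma is a coordinate form of results of Segre and Korchmáros; see [8, §3].

**Lemma 7.** *Let $u,v\in\mathbb F^2$ be linearly independent, and put $\pi=Q(u)Q(v)Q(u-v)$. The number of pairs $(P,\gamma)\in\mathbb F^2\times\mathbb F^*$ with*
$$P,\quad P+\gamma u,\quad P+\gamma v\ \in C$$
*is $0$ if $\pi=0$, and is $1+\chi(-\Delta\pi)$ otherwise.*

*Proof.* A line whose direction is a zero of $Q$ contains at most one affine point of $C$. This settles the case $\pi=0$, so assume $\pi\ne0$.

If $\Delta=0$, choose affine coordinates in which $C$ is $y=x^2$. The chord through the points with abscissae $x_i,x_j$ has slope $x_i+x_j$. The directions of $u,v,u-v$ prescribe three distinct finite slopes, and so determine a unique triple of distinct abscissae. The resulting triangle has sides parallel to those of $(0,u,v)$, so it corresponds to exactly one pair $(P,\gamma)$.

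If $\Delta\ne0$, write $P=\gamma p$ and $\beta(u,v)=Q(u+v)-Q(u)-Q(v)$. The conditions become
$$\beta(p,u)=-Q(u),\qquad \beta(p,v)=-Q(v),\qquad \gamma^2Q(p)=1.$$
The first two determine $p$. Solving them in the basis $u,v$ gives
$$Q(p)=\frac{Q(u)Q(v)\bigl(Q(u)+Q(v)-\beta(u,v)\bigr)}{4Q(u)Q(v)-\beta(u,v)^2}=\frac{\pi}{-\Delta\det(u,v)^2}.$$
So there are $1+\chi(-\Delta\pi)$ choices for $\gamma$. ∎

For $\lambda\in\mathbb F_q^*$, put
$$D_\lambda=\{\mu\in\mathbb F:\mathrm{Nm}(\mu)=\lambda\},\qquad \theta=|D_\lambda|=\frac{n-1}{q-1}.$$
Call the sets $y=mx^q+b'$ with $m\in D_\lambda$ the *$\lambda$-lines*. The slope between any two points of a $\lambda$-line lies in $D_\lambda$. Write $\psi(\mu)=\chi(Q(1,\mu))$, and define
$$S_\lambda=\chi(-\Delta)\sum_{\mu\in D_\lambda}\ \sum_{r\in\mathbb F\setminus\mathbb F_q}\psi(\mu)\,\psi(\mu r^{q-1})\,\psi\bigl(\mu(r-1)^{q-1}\bigr).$$

**Lemma 8.** *Suppose that $S_\lambda\ge-\theta n/5$ for some $\lambda\in\Lambda$. Then every arc of $\Pi_\Lambda$ whose affine points lie on $C$ has fewer than $n-\sqrt n/10$ points.*

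*Proof.* For $\mu\in D_\lambda$ and $r\in\mathbb F\setminus\mathbb F_q$, put $u=(1,\mu)$ and $v=(r,\mu r^q)$. The vectors $u,v,u-v$ have the three distinct slopes
$$\mu,\qquad \mu r^{q-1},\qquad \mu(r-1)^{q-1}. \tag{13}$$
Every triple $(P,P+\gamma u,P+\gamma v)$ with $\gamma\neq0$ lies on a $\lambda$-line, with $m=\mu\gamma^{1-q}$. The ordered triple determines $P,\gamma,\mu$ and $r$.

For each $r$, at most six values of $\mu$ make one of the slopes (13) a root of $Q(1,X)$. By Lemma 7, the number of ordered triples of distinct affine points of $C$ on a common $\lambda$-line is therefore at least
$$(\theta-6)(n-q)+S_\lambda\ge\tfrac34\theta n.$$

A $\lambda$-line lies on an irreducible curve of degree $q$, so it contains at most $2q$ points of $C$. A given affine point of $C$ is joined by $\lambda$-lines to at most $\theta$ other points of $C$, one for each slope in $D_\lambda$. It thus occurs in at most $3\cdot\theta\cdot2q$ of the ordered triples.

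An arc omits a point from each triple, so it omits at least $n/(8q)\ge\sqrt n/8$ affine points of $C$. Allowing for two points at infinity, its size is at most $n+3-\sqrt n/8<n-\sqrt n/10$. ∎

When $h=2$, fix $\omega\in\mathbb F\setminus\mathbb F_q$. For each $\lambda$ choose $\mu_\lambda\in D_\lambda$, with $\mu_1=1$, and put
$$B_\lambda(s_1,s_2)=Q\bigl(s_1+\omega s_2,\ \mu_\lambda(s_1+\omega^qs_2)\bigr).$$

**Lemma 9.** *We have $S_\lambda\ge-\theta n/5$ in each of the following cases:*

(i) $\Delta=0$;

(ii) $\Delta\ne0$, $a=c=0$ *and* $\eta(\lambda)=\chi(-b)$;

(iii) $\Delta\ne0$, $(a,c)\ne(0,0)$ *and* $h\ge3$;

(iv) $\Delta\ne0$, $h=2$, *and $B_\lambda$ is not a scalar multiple of a form over $\mathbb F_q$.*

*Proof.* In case (i), $S_\lambda=0$. In case (ii), $\Delta=b^2$ and $q-1$ is even, so every pair $(\mu,r)$ contributes $\chi(-b\mu)=1$ to $S_\lambda$.

(iii) The polynomial $Q(1,X)$ has only simple roots in $\mathbb K$, and at least one is nonzero. Fix $\mu\in D_\lambda$ and put $g(X)=Q(1,\mu X^{q-1})$. The nonzero roots of $g$ are simple, and the multiplicity of $0$ is even. So the set $R$ of roots of odd multiplicity is a union of one or two cosets of $\mathbb F_q^*$ in $\mathbb K^*$.

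If $g(X)g(X-1)$ were a constant times a square, then $R+1=R$. Multiplying by elements of $\mathbb F_q^*$ would give $R+e=R$ for every $e\in\mathbb F_q$. Then $q$ would divide $|R|\in\{q-1,2q-2\}$, which is impossible.

So (F3) applies to $g(X)g(X-1)$, whose degree is at most $4q-4$. For each $\mu$, the inner sum in $S_\lambda$ has absolute value at most
$$(4q-5)\sqrt n+q\le4q\sqrt n\le4n/\sqrt q<n/5.$$

(iv) Let $\overline B_\lambda$ be obtained from $B_\lambda$ by raising its coefficients to the power $q$. The two forms are squarefree and not proportional. Their product therefore has at least two simple linear factors. Hence the polynomial $B_\lambda(s,1)\overline B_\lambda(s,1)\in\mathbb F_q[s]$ has a simple root in $\mathbb K$.

As $s$ runs over $\mathbb F_q$, the element $\mu=\mu_\lambda(s+\omega^q)/(s+\omega)$ runs over $D_\lambda\setminus\{\mu_\lambda\}$, and
$$\psi(\mu)=\eta\bigl(B_\lambda(s,1)\overline B_\lambda(s,1)\bigr).$$
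By (F3), $|\sum_{\mu\in D_\lambda}\psi(\mu)|\le3\sqrt q+1$.

The slopes (13) determine $u$, then $v$, and hence $(\mu,r)$. There are $(q+1)q(q-1)$ pairs $(\mu,r)$. So (13) runs exactly once over the ordered triples of distinct elements of $D_\lambda$. At most $3\theta^2$ ordered triples have a repeated entry, and therefore
$$|S_\lambda|\le(3\sqrt q+1)^3+3(q+1)^2<\theta n/5.\qquad∎$$

### Proof of Theorem 1

The plane $\Pi_\Lambda$ contains all but $|\Lambda|\theta\le n/1000$ parallel classes of $\mathrm{AG}(2,n)$. Suppose it has an arc with at least $n-\sqrt n/10$ points. By Theorem 2, the affine points of this arc lie on a conic $C$. By Lemma 8, we reach a contradiction once Lemma 9 applies to some $\lambda\in\{1,\lambda_0\}$.

If $\Delta=0$, case (i) applies. If $\Delta\ne0$ and $a=c=0$, case (ii) applies to one of $1,\lambda_0$. So assume that $\Delta\ne0$ and $(a,c)\ne(0,0)$. If $h\ge3$, case (iii) applies.

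Let $h=2$, and suppose that (iv) fails for $\lambda$. Then $\overline B_\lambda=\zeta B_\lambda$ for some $\zeta$ of norm 1. In the variables $\xi=s_1+\omega s_2$ and $\bar\xi=s_1+\omega^qs_2$, which conjugation interchanges,
$$B_\lambda=a\xi^2+b\mu_\lambda\xi\bar\xi+c\mu_\lambda^2\bar\xi^{\,2}.$$
Comparing coefficients of $\xi^2$ gives $(c\mu_\lambda^2)^q=\zeta a$. Taking norms,
$$\lambda^2\,\mathrm{Nm}(c)=\mathrm{Nm}(a).$$
Since $\lambda_0^2\ne1$ and $(a,c)\ne(0,0)$, this cannot hold for both $\lambda=1$ and $\lambda=\lambda_0$. So (iv) applies to one of them. ∎

## 5. The ovals of the Hall planes

We now prove Theorem 3. Take $h=2$ and $\Lambda=\{1\}$, and use the coordinates $(s_1,s_2)\in\mathbb F^2$ defined by
$$(x,y)=(s_1+\omega s_2,\ s_1+\omega^qs_2).$$
The $1$-lines become the cosets of the sets $\gamma\mathbb F_q^2$, so $\Pi_{\{1\}}$ is the Hall plane. Call these lines and their points at infinity *new*, and call the other points at infinity *old*. We use repeatedly that every element of $\mathbb F_q$ is a square in $\mathbb F$.

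Let $K$ be an oval. Since $q+1\le q^2/1000$, Theorem 2 shows that its affine points lie on a conic $C$. By Lemma 8 and cases (i) and (iv) of Lemma 9, after a translation $C$ has equation
$$B(P)=\kappa,$$
where $B$ is a nondegenerate form over $\mathbb F_q$ and $\kappa\in\mathbb F^*$. The form $B$ splits over $\mathbb F$, so $C$ has exactly $n-1$ affine points. Hence $K$ consists of all these points and two points at infinity.

Three points of $C$ on a new line have the form $P,P+\gamma u,P+\gamma v$ with $u,v\in\mathbb F_q^2$ independent. By Lemma 7 with $Q=B/\kappa$, such triples exist if and only if $\kappa$ is a square. So $\kappa$ is a nonsquare.

Next we show that $K$ contains no new point. Fix $\gamma\in\mathbb F^*$ and put $\alpha=\kappa/\gamma^2$. This is a nonsquare, so $\alpha\notin\mathbb F_q$. Applying (F3) to $(X-\alpha)(X-\alpha^q)$ shows that $\alpha-e$ is a square in $\mathbb F$ for some $e\in\mathbb F_q$. Necessarily $e\ne0$.

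A nondegenerate binary form over $\mathbb F_q$ represents every nonzero element. Choose $u\in\mathbb F_q^2$ with $B(u)=e$, and choose a nonzero $u'\in\mathbb F_q^2$ orthogonal to $u$. Then $B(u')\in\mathbb F_q^*$, so some $\zeta\in\mathbb F$ satisfies
$$\zeta^2B(u')=\kappa-\gamma^2e.$$
The two points $\zeta u'\pm\gamma u$ lie on $C$ and in the same coset of $\gamma\mathbb F_q^2$. So the corresponding new point is not in $K$.

An old point not on $C$ lies on a line through two affine points of $C$, so it is not in $K$ either. Thus the two infinite points of $K$ are old points of $C$. In particular, $B$ has no nontrivial zero in $\mathbb F_q^2$, and $K$ has the stated form.

Conversely, let $B$ be anisotropic and $\kappa$ a nonsquare. Both infinite points of $C$ are then old, and we have seen that no new line contains three points of $C$. The remaining lines meet $C$ in at most two points because $C$ is a conic. So $C$ is an oval of the Hall plane.

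Finally, translations, scalar multiplications and the elements of $\mathrm{GL}(2,q)$ are collineations of the Hall plane. All anisotropic binary forms over $\mathbb F_q$ are equivalent under $\mathrm{GL}(2,q)$, and scalar multiplications change $\kappa$ by arbitrary nonzero squares. So these ovals form one orbit. ∎

## 6. Remarks

1. In a plane of odd order, the tangents of an oval form an oval of the dual plane. So the duals of the planes in Theorem 1 also have no ovals.

2. The order of magnitude $\sqrt n$ in Theorems 2 and 4 is best possible. For large square $n$, the plane $\mathrm{PG}(2,n)$ has complete arcs of size $n-\sqrt n+1$ [10], and these do not lie on conics. We have not optimised the numerical constants.

3. Odd characteristic is essential in Steps 3 and 6. We do not settle whether infinitely many planes of even order have no ovals.
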